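\documentclass{amsart}
\usepackage{amssymb}
\title{A Flexible Smooth Sphere in $\mathbf{R}^3$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\jx}{\langle x\rangle}

\begin{document}
\subjclass[2020]{Primary 53C24; Secondary 53A05, 35M10, 58C15}
\keywords{Bending, Euler's rigidity conjecture, isometric embedding, equations of mixed type}

\begin{abstract}
We construct a $C^\infty$ embedded sphere in $\mathbf{R}^3$ with a smooth isometric deformation that is not a rigid motion. Thus Euler's rigidity conjecture fails for smooth closed surfaces. The metric is rotationally symmetric, the embedding is not, and the deformation slides the surface along itself. The surface can be taken arbitrarily $C^1$ close to a round sphere, with Gauss curvature greater than any given negative number.
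\end{abstract}
\maketitle

\section{Introduction}
One of the oldest questions about surfaces is whether a closed one can be bent. A \emph{bending} of $f:M\to\mathbf{R}^3$ is a continuous family of immersions $f_t$, with $f_0=f$, all inducing the same metric. It is \emph{trivial} if $f_t=A_t\circ f$ for Euclidean motions $A_t$. Euler's conjecture asserts that closed surfaces have only trivial bendings. It fails for $C^1$ surfaces, by the method of Nash and Kuiper \cite{Kuiper}, and for polyhedra \cite{Connelly}. It holds for ovaloids \cite{CV1} and for certain tight surfaces \cite{Nirenberg}. For general surfaces of class $C^2$ or better it has remained open \cite{Ghomi,Sabitov}. Cohn-Vossen \cite{CV2} found closed surfaces of revolution with infinitesimal bendings. Isometric but noncongruent closed surfaces are known even among analytic immersed tori \cite{BHS} and smooth tight surfaces \cite{GQRZ}, but these constructions give no continuous family. Sabitov \cite{Sabitov} considered the conjecture for \emph{sliding} bendings, which move a surface along itself, and excluded them for surfaces of revolution of genus zero.

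In this paper we show that the conjecture is false for $C^\infty$ embedded spheres. We construct a metric on $S^2$, invariant under the rotations $R_t$ about an axis, and an isometric embedding $f$ which is not a surface of revolution. Then $f\circ R_t$ is a nontrivial bending: it changes the distances in space between points of the surface (Theorem \ref{main} and Corollary \ref{euler}). It is a sliding bending, so the image stays the same as a set. We do not decide whether a bending can change the congruence class of the image.

The plan loosely resembles Xu's treatment of pseudoholomorphic curves in the nearly K\"ahler $\mathbf{CP}^3$ \cite{Xu}. He attacks a nonintegrable system by adding an equation, the vanishing of an invariant of the second fundamental form. A double fibration of a flag manifold then carries these null-torsion curves to a system that can be solved explicitly, Bryant's contact system \cite{Bryant}. Here we pass through the manifold of point-plane flags to the dual surface, and we add the equation $\tau=0$, where $\tau$ compares the second fundamental form with a model on the band $K\le0$. Where $\tau$ vanishes, the linearized problem on the band is a harmonic oscillator up to a bounded potential. Its small divisors are then explicit, and an arithmetic choice of the width of the band keeps them away from zero. The Nash--Moser theorem solves the two equations together, bifurcating from a surface like Cohn-Vossen's.

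Several other ingredients have precedents. The reduction to a scalar equation is due to Darboux, and its relation to polar duality is discussed in \cite{Izmestiev}. The bifurcation is set up as in \cite{CR}. The model on the band is a global form of Cibrario's normal form \cite{Cibrario}, and adjusting a parameter to keep a rotation number fixed goes back to Arnold and Moser \cite{Moser}. Straightening the principal part in a small divisor problem appears in \cite{PT}. The use of badly approximable frequencies to get a bounded inverse appears in \cite{Bambusi}.

\section{Structure Equations, the Dual Surface and the Model Band}
Let $M$ be the unit sphere, with round metric $g_0$ and area density $dA_0$. Away from the poles we write its points as $(\cos\theta,\sin\theta,x)/\jx$, where $\jx=\sqrt{1+x^2}$. The rotation $R_t$ adds $t$ to $\theta$. We write $|\cdot|_n$, $\|\cdot\|_n$ and $\|\cdot\|$ for the $C^n$, $H^n$ and $L^2$ norms. Densities are identified with functions by means of $dA_0$ when convenient.

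Let $g$ be a metric on $M$, and let $r>0$ be a function such that $g-dr^2$ is positive definite. Put
\begin{equation}\label{str}
\hat g=r^{-2}(g-dr^2),\quad F=1/r,\quad B=\nabla^2F+F\hat g,\quad
\mathcal{E}(g,r)=(\hat K-1)\,d\hat A .
\end{equation}
Here the connection, the curvature $\hat K$ and the area density $d\hat A$ are those of $\hat g$. For a symmetric tensor $h$ write $h^c=(\tr h)\hat g-h$.

\begin{lemma}\label{darboux}
If $\mathcal{E}(g,r)=0$, there is an isometry $\nu$ of $(M,\hat g)$ onto the unit sphere, and $f=r\nu$ is an isometric embedding of $(M,g)$. At any pair $(g,r)$, the derivative of $\mathcal{E}$ with respect to $r$ is the symmetric operator
\begin{equation}\label{lin}
L(g,r)u=\big(\dv(B^c\nabla u)+(\tr B)u\big)\,d\hat A .
\end{equation}
\end{lemma}
\begin{proof}
A metric of curvature $1$ on $S^2$ is round, so $\nu$ exists. The map $f$ is a radial graph, and $df\cdot df=dr^2+r^2\hat g=g$.

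When $r$ varies in the direction $u$, the variation of $\hat g$ is
\[-2uF\hat g+2\,dF\,du=-2uB+\mathcal{L}_{u\nabla F}\,\hat g .\]
A variation $h$ of $\hat g$ changes $\mathcal{E}$ by $-\frac12(\dv\dv h^c+\tr h)\,d\hat A$. Hence the derivative of $\mathcal{E}$ is
\[\big(\dv\dv(uB^c)+u\tr B+\dv((\hat K-1)u\nabla F)\big)\,d\hat A .\]
The Ricci identity gives $\dv B^c=(1-\hat K)\,dF$, and (\ref{lin}) follows.
\end{proof}

In local coordinates $L$ has the form $(\partial_i(A^{ij}\partial_ju)+cu)\,dy^1dy^2$, where
\begin{equation}\label{symbol}
(A^{11},A^{12},A^{22})=(B_{22},-B_{12},B_{11})/\sqrt{\det\hat g}.
\end{equation}
Geometrically, $f$ lifts by its tangent planes to the manifold of point-plane flags. The other projection of the lift is the polar dual of $f$. This is the front with normal $\nu$ and support function $F$, and $B$ is its tensor of radii of curvature. The second fundamental form of $f$ is a nonzero multiple of $B$, and the Gauss curvature of $f$ is
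\begin{equation}\label{gauss}
K=F^4(F^2+|\nabla F|^2)^{-2}\det B .
\end{equation}

We describe surfaces of revolution by a smooth even function $\beta(x)>0$ which equals $1/\jx$ for large $|x|$. Put $b=-\beta'/x$, and let $\Phi$ be the even function with $\Phi(0)=\beta(0)$ and $\Phi''=b$. Then $\Phi-x\Phi'=\beta$, and $\Phi=\jx+c|x|$ for large $|x|$. So $F=\Phi/\jx$ is smooth on $M$. When it is positive we set
\[r_\beta=1/F,\qquad g_\beta=dr_\beta^2+r_\beta^2g_0,\qquad L_\beta=L(g_\beta,r_\beta).\]
Here $\hat g=g_0$, so $\mathcal{E}(g_\beta,r_\beta)=0$. Direct computation gives
\begin{equation}\label{rev}
B=\frac{b\,dx^2+\beta\,d\theta^2}{\jx},\qquad
L_\beta\frac{\psi}{\jx}=\jx\big((\beta\psi_x)_x+b(\psi_{\theta\theta}+\psi)\big)\,dx\,d\theta .
\end{equation}
Thus the function $\psi(x)e^{ij\theta}/\jx$, which we say has \emph{mode} $j$, is annihilated by $L_\beta$ when
\begin{equation}\label{mode}
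(\beta\psi')'=(j^2-1)\,b\,\psi .
\end{equation}

Near the north pole the dual surface is round and $L_\beta=\Delta+2$. With $w=e^{i\theta}/(\jx+x)$, every holomorphic function $h(w)$ gives the solution
\[\operatorname{Re}\Big(h'-\frac{2\bar wh}{1+|w|^2}\Big).\]
This is the Weierstrass formula: the solution is read off from the integral curve $[1:h-\frac12wh':w:\frac12h']$ of Bryant's contact system. Taking $h=w^{j+1}$ we obtain, for large $x$, the solutions
\begin{equation}\label{weier}
\psi_j=(j\jx+x)(\jx+x)^{-j}
\end{equation}
of (\ref{mode}). For $j\ge0$, the solutions of mode $j$ that are smooth at the north pole are the multiples of $\psi_j$. For $j\geq2$ the second solution $\psi_{-j}$ is unbounded.

Finally we define the model. Let $a$ be $\sqrt2$ divided by a large integer. Since $a$ is a quadratic irrational, there is $\gamma>0$ such that
\begin{equation}\label{dioph}
j\,|ja-l|\ge\gamma\qquad\text{for all integers } j\ge1 \text{ and } l .
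\end{equation}
Put $\kappa(s)=s^2-a$. On $|s|\le3\sqrt a$, let $\omega(s)$ be the even solution of $\omega''=\kappa\omega$ with $\omega(0)=1$. Then $\omega=1+O(a^2)$ and $s\omega'=O(a^2)$. Define a change of variable and a profile by
\[x=s/\omega,\qquad \beta_*=\omega-s\omega' .\]
One finds $dx/ds=\beta_*/\omega^2$ and $b_*=\kappa\omega^4/\beta_*$. Wherever $\beta=\beta_*$, the formulas (\ref{rev}) become
\begin{equation}\label{model}
B=\frac{\beta_*}{\jx}\,B_0,\qquad
L_\beta\frac{\Psi}{\omega\jx}=\omega\jx\,(\Psi_{ss}+\kappa\Psi_{\theta\theta})\,ds\,d\theta ,
\end{equation}
where $B_0=\kappa\,ds^2+d\theta^2$. We will use the two equatorial bands
\[H=\{|s|\le\sqrt a\},\qquad N=\{|s|<\tfrac32\sqrt a\}.\]

We use the language of tame maps and the following results of Hamilton \cite{Hamilton}. Smooth sections over compact manifolds with boundary form tame Fr\'echet spaces, and so do the sections invariant under a finite group. Nonlinear differential operators, composition, and inversion of diffeomorphisms are smooth tame maps. If a smooth tame family of invertible linear maps has a continuous tame family of inverses, the latter is smooth tame \cite[Theorem II.3.1.1]{Hamilton}. The main tool is the implicit function theorem with quadratic error.

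\begin{theorem}[{\cite[Theorem III.3.3.1]{Hamilton}}]\label{NM}
Let $\mathcal{A}(z,\epsilon)$ be a smooth tame map between tame Fr\'echet spaces, defined near $(z_0,0)$, with $\mathcal{A}(z_0,0)=0$. Suppose there are smooth tame maps $V(z,\epsilon)k$, linear in $k$, and $Q(z,\epsilon)\{k',k\}$, bilinear in $k'$ and $k$, such that
\[D_z\mathcal{A}(z,\epsilon)\,V(z,\epsilon)k=k+Q(z,\epsilon)\{\mathcal{A}(z,\epsilon),k\}.\]
Then every neighborhood of $z_0$ contains a solution of $\mathcal{A}(z,\epsilon)=0$ for each sufficiently small $\epsilon$.
\end{theorem}

\section{Bendings of the Sphere}
We begin with an infinitesimally flexible surface of revolution containing the model band.

\begin{lemma}\label{profile}
Let $\delta>0$ be small. For all sufficiently small $a$ there is a profile $\beta$ with the following properties.
\begin{enumerate}
\item $\beta=\beta_*$ on $N$, and $\beta=1/\jx$ for $|x|\ge\delta$.
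\item $b>0$ outside $H$, and $-2a\le b\le3$ everywhere.
\item For some $j\ge2$, the kernel of $L_\beta$ contains a nonzero smooth function of mode $j$ that is even in $x$.
\end{enumerate}
Moreover $|F-1|_1\le C\delta$, with $C$ an absolute constant.
\end{lemma}
\begin{proof}
The profiles satisfying (1) and (2) form a convex set. For each of them $\Phi-\jx$ vanishes to second order at $0$, has second derivative bounded by $4$, and equals $c|x|$ for $|x|\ge\delta$. This gives the last assertion, and in particular $F>0$.

Let $j$ be the integer part of $a^{-7/8}$, so that $ja\to0$ and $j^2a^{3/2}\to\infty$ as $a\to0$. Write $N=\{|x|<x_1\}$. Choose $\beta^+$ and $\beta^-$ in the convex set such that
\[\beta^+=\beta_*\ \text{ for } |s|\le3\sqrt a,\qquad \int_{x_1}^{\delta/2}b^-\,dx\le j^{-2}.\]
To do so, keep $b^\pm$ positive and very small from the end of the prescribed part to $x=\delta/2$. Then $\beta^\pm(\delta/2)=1+o(1)$. The remaining drop of about $\delta^2/2$ can be made on $[\delta/2,\delta]$ with $0<b\le3$.

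For a profile on the segment from $\beta^-$ to $\beta^+$, let $\psi$ be the even solution of (\ref{mode}) with $\psi(0)=1$. On the interval around $0$ where $\beta=\beta_*$ we have $\psi=1+O(j^2a^2)$, and therefore
\[\beta\psi'=(j^2-1)\big(s^3/3-as+o(a^{3/2})\big).\]
For $\beta^+$ this is positive at $s=3\sqrt a$. For $\beta^-$ it tends to $-\infty$ at $x_1$. On $[x_1,\delta/2]$ it can increase by at most $2$ while $0<\psi\le2$. So for $\beta^-$ the function $\psi$ has a zero.

Consider two conditions on the profile. The first is that $\psi$ has a zero. The second is that $\psi>0$ on $[0,x_2]$ and $\psi'(x_2)>0$ for some $x_2>0$ outside $H$. Both conditions are open, and each holds at one end of the segment. They exclude each other, because $b>0$ outside $H$. So some profile satisfies neither. Its solution $\psi$ is positive and eventually nonincreasing, hence bounded. It is therefore a multiple of $\psi_j$ for $x\ge\delta$, which proves (3).
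\end{proof}

Fix such $\delta$, $a$ and $\beta$, and write $L_0=L_\beta$. Constants may now depend on these choices. The operator $L_0$ is elliptic outside $H$ and hyperbolic in its interior. For a large constant $\Lambda$, the operator $L_0+\Lambda\partial_\theta^2$ is elliptic on all of $M$. Let $d$ be the distance to $H$, and put
\[\mathcal{X}=\{u\in L^2: L_0u\in L^2\},\qquad \|u\|_{\mathcal{X}}^2=\|u\|^2+\|L_0u\|^2 .\]

\begin{lemma}\label{gap}
Smooth functions are dense in $\mathcal{X}$. The kernel of $L_0$ is finite dimensional and consists of smooth functions. The image $L_0\mathcal{X}$ is its orthogonal complement in $L^2$. For $u\in\mathcal{X}$,
\begin{equation}\label{weighted}
\|d^3\nabla^2u\|+\|d^2\nabla u\|\le C\|u\|_{\mathcal{X}} .
\end{equation}
\end{lemma}
\begin{proof}
On mode $j$, the operator $L_0$ agrees with the symmetric elliptic operator $L_0+\Lambda(\partial_\theta^2+j^2)$. So elliptic regularity and the Fredholm alternative hold on each mode. Since different modes are orthogonal in $\mathcal{X}$, smooth functions are dense. The assertions on the kernel and the image will follow once we show that
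\begin{equation}\label{high}
\|u\|\le C\|L_0u\|
\end{equation}
for smooth $u$ of mode $j$, uniformly for large $|j|$.

Let $\chi(x)$ be a cutoff supported in $N$ and equal to $1$ near $H$. Let $\chi_1(x)$ vanish near $H$ and equal $1$ near the support of $1-\chi$. On the real line, the spectrum of the oscillator $-\partial_s^2+j^2(s^2-a)$ consists of the numbers
\[|j|\,(2l+1-|j|a),\qquad l=0,1,2,\dots\]
By (\ref{dioph}) they all have absolute value at least $\gamma$. Thus (\ref{model}) gives $\|\chi u\|\le C\|L_0(\chi u)\|$, and consequently
\[\|u\|\le C\|L_0u\|+C\|\chi_1u\|_1 .\]
By ellipticity outside $H$,
\[|j|\,\|\chi_1u\|_1=\|\partial_\theta(\chi_1u)\|_1\le C\|\chi_1u\|_2\le C\|u\|_{\mathcal{X}}.\]
These two inequalities prove (\ref{high}).

Away from $H$, (\ref{weighted}) is the usual elliptic estimate. Near $H$ we use (\ref{model}). The substitution $s=\pm(\sqrt a+\rho S)$, $\theta=\rho^{3/2}\Theta$ turns $\rho^2(\partial_s^2+\kappa\partial_\theta^2)$ into $\partial_S^2+(\kappa/\rho)\partial_\Theta^2$. This is elliptic on $\frac12\le S\le4$, uniformly for small $\rho$. Summing interior estimates over unit intervals of $\Theta$, we obtain
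\[\rho^3\|\nabla^2\Psi\|+\rho^{3/2}\|\nabla\Psi\|\le C\big(\rho^2\|\Psi_{ss}+\kappa\Psi_{\theta\theta}\|+\|\Psi\|\big).\]
Here the norms on the left are taken over $1\le S\le2$, and those on the right over $\frac12\le S\le4$. Squaring and summing over dyadic $\rho$ gives (\ref{weighted}).
\end{proof}

By Lemmas \ref{profile} and \ref{gap} there is a largest integer $m\ge2$ such that the kernel of $L_0$ contains a nonzero function
\[e=\psi(x)\cos(m\theta)/\jx\]
with $\psi$ even. Let $\Gamma$ be the finite group generated by $R_{2\pi/m}$, $\theta\mapsto-\theta$ and $x\mapsto-x$. From now on \emph{invariant} means invariant under $\Gamma$.

The invariant kernel of $L_0$ is spanned by $e$. Indeed, each mode contains at most one smooth solution up to scale. The modes $2m,3m,\dots$ are excluded by the choice of $m$. The solution of mode $0$ is $x/\jx$, which is odd.

Next we perturb $L_0$ without changing its principal part on $H$. Consider the operators
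\begin{equation}\label{pert}
Pu=\dv_{g_0}(G\nabla u)+qu,\qquad G|_H=0,
\end{equation}
where the symmetric tensor $G$ and the function $q$ are smooth and invariant. Put $|P|_n=|G|_n+|q|_n$.

\begin{lemma}\label{inverse}
Let $\varrho_0$ be a smooth invariant function that is not orthogonal to $e$. Suppose that $\varrho$ is smooth and invariant, and that $|P|_4+|\varrho-\varrho_0|_0$ is small. Then for every smooth invariant $h$ the equation
\[(L_0+P)u+c\varrho=h\]
has a unique solution with $c\in\mathbf{R}$ and with $u$ smooth, invariant and orthogonal to $e$. The map $(P,\varrho,h)\mapsto(u,c)$ is smooth tame.
\end{lemma}
\begin{proof}
All derivatives of $G$ vanish on $\partial H$. So $|G|\le C|P|_3\,d^3$ and $|\nabla G|\le C|P|_3\,d^2$, and (\ref{weighted}) gives
\begin{equation}\label{relative}
\|Pu\|\le C|P|_3\|u\|_{\mathcal{X}} .
\end{equation}
By Lemma \ref{gap}, the map $(u,c)\mapsto L_0u+c\varrho_0$ is an isomorphism from the invariant part of $(\mathcal{X}\cap e^\perp)\times\mathbf{R}$ onto the invariant part of $L^2$. By (\ref{relative}) the perturbed map is one too. We get a unique solution with $\|u\|_{\mathcal{X}}+|c|\le C\|h\|$.

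Put $T=L_0+P$, and let $\Pi$ be the projection onto the whole kernel of $L_0$. For every $v\in\mathcal{X}$, invariant or not, Lemma \ref{gap} and (\ref{relative}) give
\[\|v\|_{\mathcal{X}}\le C(\|Tv\|+\|\Pi v\|).\]
The operator $\partial_\theta$ commutes with $L_0$ and $\Pi$. Its iterated commutators with $P$ again have principal coefficients vanishing on $H$, so they obey (\ref{relative}). Applying the last inequality to difference quotients in $\theta$, we find inductively that $\partial_\theta^nu\in\mathcal{X}$ for all $n$. The numbers $U_n=\sum_{i\le n}\|\partial_\theta^iu\|_{\mathcal{X}}$ satisfy
\[U_n\le C_n\Big(\|h\|_n+|\varrho|_n\|h\|+\sum_{i=1}^n|P|_{i+3}\,U_{n-i}\Big).\]
The norm of $\mathcal{X}$ is diagonal in the modes, so the $U_n$ obey the usual interpolation inequalities. Hence $|P|_{i+3}U_{n-i}\le C_n(|P|_4U_{n-1}+|P|_{n+3}U_0)$, and by induction
\begin{equation}\label{tangential}
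U_n\le C_n\big(\|h\|_n+(|P|_{n+3}+|\varrho|_n)\|h\|\big).
\end{equation}

To recover the other derivatives we use the elliptic equation
\[(T+\Lambda\partial_\theta^2)u=h-c\varrho+\Lambda\partial_\theta^2u .\]
Suppose all the functions $\partial_\theta^iu$ lie in $H^n$. Differentiating this equation in $\theta$ shows, by induction on $i$, that they all lie in $H^{n+2}$. So $u$ is smooth. The standard tame elliptic estimate gives
\[\|u\|_{n+2}\le C_n\big(\|h-c\varrho\|_n+\|\partial_\theta^2u\|_n+(1+|P|_{n+3})\|u\|\big).\]
Expansion in spherical harmonics shows that $\|\partial_\theta^2u\|_n\le\alpha\|u\|_{n+2}+C_{n,\alpha}U_{n+2}$ for every $\alpha>0$. With (\ref{tangential}) we get
\[\|u\|_{n}\le C_n\big(\|h\|_n+(|P|_{n+3}+|\varrho|_n)\|h\|\big).\]
This is a tame estimate. Applied to the difference of two solutions, it also gives continuity in $(P,\varrho,h)$. So the inverse is smooth tame.
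\end{proof}

We now introduce the invariant that will be made to vanish. A symmetric tensor $B'$ on $H$ with $B'_{\theta\theta}>0$ can be written uniquely as
\[B'=B'_{\theta\theta}\,(B_0+\tau),\qquad \tau=\tau_1\,ds^2+2\tau_2\,ds\,d\theta .\]
We call $\tau$ the \emph{defect} of $B'$. If $B'$ varies by its Lie derivative along a vector field $Y$ on $H$, the defect varies by
\begin{equation}\label{vardefect}
\mathcal{L}_Y(B_0+\tau)-\big(\mathcal{L}_Y(B_0+\tau)\big)_{\theta\theta}\,(B_0+\tau).
\end{equation}
For $\tau=0$ we denote this by $\mathcal{K}Y$. Its two components are
\[\mathcal{K}Y=\big(\kappa'Y^s+2\kappa(\partial_sY^s-\partial_\theta Y^\theta),\ \ \kappa\,\partial_\theta Y^s+\partial_sY^\theta\big).\]
The field $Y$ need not be tangent to $\partial H$. Put $\sigma=\sqrt{-\kappa}$, and for $\eta=\eta_1\,ds^2+2\eta_2\,ds\,d\theta$ put
\[\ell(\eta)=\int_H\frac{\eta_1}{\sigma}\,ds\,d\theta .\]

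\begin{lemma}\label{straighten}
For every smooth invariant $\eta$ with $\ell(\eta)=0$ there is a smooth invariant vector field $Y$ on $H$ with $\mathcal{K}Y=\eta$. It depends linearly and tamely on $\eta$.
\end{lemma}
\begin{proof}
The first component of $\mathcal{K}Y$, divided by $\sigma$, is $-2\partial_s(\sigma Y^s)+2\sigma\partial_\theta Y^\theta$. So $\ell\circ\mathcal{K}=0$. Let $y_0$ be affine in $s$, with $\kappa'y_0=\eta_1$ on both boundary circles. After subtracting $\mathcal{K}(y_0\partial_s)$ we may assume that $\eta=(2\kappa k_1,k_2)$ with $k_1,k_2$ smooth. This reduction loses a fixed number of derivatives.

Expand $k_1=\sum k_{1j}\cos j\theta$ and $k_2=\sum k_{2j}\sin j\theta$. For $Y^s=p(s)\cos j\theta$ and $Y^\theta=y(s)\sin j\theta$ the equations are
\begin{equation}\label{ode}
p'+\frac{\kappa'}{2\kappa}\,p=k_{1j}+jy,\qquad y'=k_{2j}+j\kappa p .
\end{equation}
The variable $\xi=\int_{-\sqrt a}^s\sigma\,ds$ runs over $[0,\pi a/2]$. In this variable (\ref{ode}) reads
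\[(\sigma p)_\xi-jy=k_{1j},\qquad y_\xi+j\sigma p=k_{2j}/\sigma .\]
The right sides are integrable in $\xi$. We require $\sigma p$ to vanish at both ends. For $j=0$ we take $y=0$, and the requirement is exactly $\ell(\eta)=0$. For $j\ge1$ the determinant of this boundary problem is $\sin(j\pi a/2)$, whose absolute value is at least $\gamma/j$ by (\ref{dioph}). So there is a unique solution, and $|y|_0\le Cj(|k_{1j}|_0+|k_{2j}|_0)$.

At either endpoint $s_0=\pm\sqrt a$ we have
\[p(s)=\frac1{\sigma(s)}\int_{s_0}^s\sigma\,(k_{1j}+jy)\,ds .\]
Near $s_0$, the function $\sigma$ is $|s-s_0|^{1/2}$ times a smooth positive function. Rescaling the interval of integration to $[0,1]$ therefore gives $|p/\kappa|_n\le C_n|k_{1j}+jy|_n$. By (\ref{ode}), $p$ and $y$ are then smooth on the closed interval, and each derivative costs one factor of $j$:
\[|p|_n+|y|_n\le C_n\sum_{i=0}^nj^{\,n-i+2}\big(|k_{1j}|_i+|k_{2j}|_i\big)\le C_n\,j^{-2}\big(|k_1|_{n+4}+|k_2|_{n+4}\big).\]
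Now sum over $j$. Invariance of the sum follows from uniqueness in each mode.
\end{proof}

The last two lemmas each leave one scalar obstruction. We remove them with two parameters, which preserve the rotational symmetry of the metric. Let $\chi$ be an even cutoff as in Lemma \ref{gap}. Let $\zeta\ge0$ be a nonzero even function, compactly supported where $|x|$ is large. For small $\lambda=(\lambda_1,\lambda_2)$ put
\[\beta_\lambda=\beta\exp(\lambda_1x^2\chi)+\lambda_2\zeta ,\]
and write $g_\lambda$, $r_\lambda$, $L_\lambda$ for the associated objects. On $H$ we have $b_\lambda/\beta_\lambda=b/\beta-2\lambda_1$. So the defect of the tensor $B$ of $(g_\lambda,r_\lambda)$ is
\begin{equation}\label{trans1}
-2\lambda_1\,dx^2,\qquad\text{and}\qquad \ell(dx^2)>0 .
\end{equation}
Next let $\varrho_0=\partial_{\lambda_2}L_\lambda e$ at $\lambda=0$. By (\ref{rev}) and integration by parts,
\begin{equation}\label{trans2}
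\int_Me\varrho_0=-\pi\int_{\mathbf{R}}\zeta\,\Big(\psi'^2+(m^2-1)\big(\psi^2/x\big)'\Big)\,dx .
\end{equation}
By (\ref{weier}), $\psi$ and its derivative behave like those of $cx^{1-m}$ as $x\to\infty$, with $c\ne0$. So the bracket is asymptotic to $-2m^2(m-1)c^2x^{-2m}$. We place the support of $\zeta$ so far out that (\ref{trans2}) is nonzero.

\begin{theorem}\label{main}
There are a $C^\infty$ metric $g$ on $S^2$, invariant under all the rotations $R_t$, a $C^\infty$ isometric embedding $f:(S^2,g)\to\mathbf{R}^3$ and an integer $m\ge2$ with the following property. If $f\circ R_t=A\circ f$ for an isometry $A$ of $\mathbf{R}^3$, then $t$ is a multiple of $2\pi/m$.

The image of $f$ is a radial graph. It can be taken arbitrarily $C^1$ close to the unit sphere, with Gauss curvature greater than any prescribed negative number.
\end{theorem}
\begin{proof}
\emph{The equations.} Let $E$ be Seeley's extension operator in the variable $s$ \cite{Seeley}, followed by a cutoff. It extends smooth functions on $H$ to smooth functions compactly supported in $N$. It is bounded in each $C^n$ norm and commutes with $\Gamma$.

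The unknown is $z=(v,\lambda,X)$, close to $z_0=(e,0,0)$. Here $v$ is an invariant function on $M$, $\lambda\in\mathbf{R}^2$, and $X$ is an invariant vector field on $H$. The formula $\varphi=\mathrm{id}+EX$, in the coordinates $(s,\theta)$, defines a diffeomorphism of $M$ that commutes with $\Gamma$ and is the identity outside $N$. For small real $\epsilon$, let $B$ and $L$ be the tensor and the operator of the pair $(g_\lambda,r_\lambda+\epsilon v)$. Define $\mathcal{A}=(\mathcal{A}_1,\tau)$ by
\[\mathcal{A}_1=\int_0^1L(g_\lambda,r_\lambda+t\epsilon v)\,v\,dt,\qquad \tau=\text{the defect of }\varphi^*B\text{ on }H .\]
This is a smooth tame map into invariant densities and invariant defects, and $\mathcal{A}(z_0,0)=0$. By Lemma \ref{darboux},
\[\epsilon\mathcal{A}_1=\mathcal{E}(g_\lambda,r_\lambda+\epsilon v),\qquad
D_z\mathcal{A}_1(\dot v,\dot\lambda,\dot X)=L\dot v+\dot\lambda_1\varrho_1+\dot\lambda_2\varrho_2,\]
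where $\varrho_i=\partial\mathcal{A}_1/\partial\lambda_i$. At $(z_0,0)$ we have $\varrho_2=\varrho_0$.

\emph{Reduction of $L$.} Let $A^{ij}$ and $A_0^{ij}$ be the principal coefficients of $\varphi^*L$ and $L_0$ in the coordinates $(s,\theta)$. By (\ref{symbol}), on $H$ we have
\[(A^{ss},A^{s\theta},A^{\theta\theta})=A^{ss}\,(1,-\tau_2,\kappa+\tau_1),\qquad A^{ss}>0 .\]
Let $D_\tau u=\partial_i(a^{ij}\partial_ju)\,ds\,d\theta$, where $(a^{ss},a^{s\theta},a^{\theta\theta})=A^{ss}(0,-E\tau_2,E\tau_1)$. This operator is supported in $N$. Put
\[\mu=1+E\Big(\sqrt{A_0^{ss}/A^{ss}}-1\Big),\qquad Tu=\mu\,(\varphi^*L-D_\tau)(\mu u).\]
The operator $T$ is symmetric and invariant, and on $H$ it has the same principal coefficients as $L_0$. Hence $T=L_0+P$ with $P$ of the form (\ref{pert}). The coefficients of $P$ are smooth tame functions of $(z,\epsilon)$ that vanish at $(z_0,0)$.

\emph{The approximate inverse.} Let $(h,\eta)$ be given, and for the moment let $\dot\lambda_1$ be arbitrary. By (\ref{trans2}) and Lemma \ref{inverse} we can solve
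\[Tu+\dot\lambda_2\,\mu\varphi^*\varrho_2=\mu\varphi^*(h-\dot\lambda_1\varrho_1)\]
for $(u,\dot\lambda_2)$, whenever $(z,\epsilon)$ is close to $(z_0,0)$. With $\dot v=(\mu u)\circ\varphi^{-1}$ this says that
\begin{equation}\label{err1}
L\dot v+\dot\lambda_1\varrho_1+\dot\lambda_2\varrho_2=h+\varphi_*D_\tau(\mu u).
\end{equation}

Let $\eta_0$ be the derivative of $\tau$ in the direction $(\dot v,\dot\lambda,0)$. The number $\ell(\eta_0)$ is an affine function of $\dot\lambda_1$, whose slope is a smooth tame function of $(z,\epsilon)$. When $\epsilon=0$ and $X=0$ the defect is given by (\ref{trans1}), and it does not depend on $v$ or $\lambda_2$. So the slope is nonzero at $(z_0,0)$, and hence nearby. We fix $\dot\lambda_1$ by requiring that $\ell(\eta-\eta_0)=0$.

Lemma \ref{straighten} now gives $Y$ with $\mathcal{K}Y=\eta-\eta_0$. Put $\dot X=d\varphi(Y)$, in the coordinates $(s,\theta)$. This variation of $X$ changes $\varphi^*B$ on $H$ by $\mathcal{L}_Y\varphi^*B$. By (\ref{vardefect}), the derivative of $\tau$ in the direction $(\dot v,\dot\lambda,\dot X)$ is
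\begin{equation}\label{err2}
\eta+\mathcal{L}_Y\tau-(\mathcal{L}_Y\tau)_{\theta\theta}\,B_0-\big(\mathcal{L}_Y(B_0+\tau)\big)_{\theta\theta}\,\tau .
\end{equation}

The map $V(z,\epsilon)(h,\eta)=(\dot v,\dot\lambda,\dot X)$ is smooth tame and linear in $(h,\eta)$. Every error term in (\ref{err1}) and (\ref{err2}) is bilinear in $\tau$ and $(h,\eta)$, with smooth tame dependence on $(z,\epsilon)$. So Theorem \ref{NM} applies. For all small $\epsilon$ there is a solution of $\mathcal{A}(z,\epsilon)=0$ as close to $z_0$ as we wish.

\emph{The embedding.} Take $\epsilon\ne0$, and put $g=g_\lambda$ and $r=r_\lambda+\epsilon v$. The metric $g$ is invariant under every $R_t$, and $\mathcal{E}(g,r)=0$. Lemma \ref{darboux} gives a smooth isometric embedding $f=r\nu$. As $\epsilon\to0$ and $z\to z_0$, the pair $(g,r)$ tends smoothly to $(g_\beta,r_\beta)$. The last assertions of the theorem therefore follow from Lemma \ref{profile} and (\ref{gauss}), by taking $\delta$ and then $a$ small.

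The group $\Gamma$ preserves $g$ and $r$, hence also $\hat g$. Through $\nu$ it acts on $\mathbf{R}^3$ by orthogonal maps, and these fix the centroid of $f$. The element $R_{2\pi/m}$ acts by a nontrivial rotation, whose axis passes through the images of the two poles. The element $x\mapsto-x$ reverses this axis. So the centroid is the origin.

Suppose that $f\circ R_t=A\circ f$. Since $R_t$ preserves area, $A$ fixes the centroid. Thus $r\circ R_t=r$, and so $v\circ R_t=v$. The component of mode $m$ of $v$ is nonzero, because $v$ is close to $e$. Hence $e^{imt}=1$.
\end{proof}

\begin{corollary}\label{euler}
There is a closed $C^\infty$ surface embedded in $\mathbf{R}^3$ that has a nontrivial bending through embeddings, smooth jointly in the point and the parameter.
\end{corollary}
\begin{proof}
Put $f_t=f\circ R_t$. Each $f_t$ is an embedding, and it induces the metric $R_t^*g=g$. By Theorem \ref{main}, no two of the maps $f_t$ with $0\le t<2\pi/m$ differ by an isometry of $\mathbf{R}^3$.
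\end{proof}

\begin{remark}
The band of negative curvature cannot be removed. Where $K>0$, the variation of the second fundamental form under an infinitesimal bending is a quadratic differential satisfying a Cauchy--Riemann equation. On a whole sphere it vanishes for reasons of degree, just as the torsion of a rational curve does in \cite{Xu}. Theorem \ref{main} shows that the hypothesis $K>0$ in this rigidity statement cannot be weakened to $K>-c$ for any $c>0$, even for surfaces $C^1$ close to the unit sphere.
\end{remark}

A distance preserving map between subsets of $\mathbf{R}^3$ extends to an isometry of $\mathbf{R}^3$. So for $0<t<2\pi/m$ there are points $p,q$ with $|f_t(p)-f_t(q)|\ne|f(p)-f(q)|$, although every curve on the surface keeps its length. If $f_t$ is followed by the ambient rotation through $-t$ about the axis, each point of the surface stays near its original position while a small ripple travels around the equator.

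\end{document}
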